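\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Kazhdan subgroups of diffeomorphism groups]{Direct products and the Kazhdan subgroups of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension $d$. We prove that $\Diff^1(M)$ contains at most $5d/2$ pairwise commuting infinite subgroups with property (T). Hence, for $n>15d$, no finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ acts faithfully on $M$ by $C^1$ diffeomorphisms. This determines, up to a constant factor, the least dimension in which $\Aut(F_n)$ virtually acts faithfully. The main step concerns a Kazhdan group preserving an ergodic measure and a measurable Riemannian metric. We show that the measure is the image of a compact homogeneous manifold of dimension at most $d$. This step also proves the volume preserving case of Zimmer's finiteness conjecture, in regularity $C^1$, for lattices in all linear semisimple groups whose simple factors have higher rank.
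\end{abstract}
\maketitle

\section{Introduction}

In dimension one, many obstructions to smooth group actions come from commutation. Kim and Koberda \cite{KK} showed, for instance, that $(G\times\Z)*\Z$ has no faithful $C^2$ action on the circle unless $G$ is virtually metabelian. This article develops an obstruction of the same kind in every dimension.

The motivation comes from the Zimmer program, which predicts that a large rigid group cannot act on a manifold of small dimension \cite{Fisher}. For lattices in Lie groups, the known proofs use the dynamics of the ambient group. Automorphism groups of free groups are expected to behave like lattices, but they have no ambient Lie group. We use their commuting subgroups instead.

\subsection{Statement of results}

Throughout, $M$ is a closed connected smooth manifold of dimension $d\ge1$. A \emph{Kazhdan group} is a countable group with property (T).

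\begin{thm}\label{t:main}
Let $H_1,\dots,H_\ell$ be Kazhdan groups, where $\ell>5d/2$. In every $C^1$ action of $H_1\times\dots\times H_\ell$ on $M$, at least one factor has finite image.
\end{thm}

No invariant measure is assumed. The bound has the right order, since $\SL_3(\Z)^\ell$ acts faithfully on $(S^2)^\ell$. Some hypothesis on the factors is needed, since any number of free groups can act with disjoint supports.

The proof rests on the following statement about a single group. We write $\Fr M$ for the frame bundle of $M$.

\begin{thm}\label{t:frames}
Let a Kazhdan group $G$ act on $M$ by $C^1$ diffeomorphisms. Suppose that $G$ preserves an ergodic probability measure $\tilde\nu$ on $\Fr M$, with projection $\nu$ to $M$. Then there are a compact Lie group $K$, a homomorphism $G\to K$ with dense image, and a closed subgroup $L\le K$ such that:
\begin{enumerate}
\item $\dim K/L\le d$;
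\item some measurable $G$--equivariant map $K/L\to M$ carries the $K$--invariant probability measure to $\nu$.
\end{enumerate}
\end{thm}

The first application is to automorphisms of the free group $F_n$.

\begin{cor}\label{c:aut}
If $n>15d$, then every $C^1$ action on $M$ of a finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ has infinite kernel. Consequently, the least dimension of a closed connected manifold on which a finite index subgroup of $\Aut(F_n)$ acts faithfully by $C^1$ diffeomorphisms lies between $n/15$ and $3n$.
\end{cor}

The second application is to lattices. Let $\GG$ be a connected semisimple Lie group with Lie algebra $\mathfrak g$. Let $n(\GG)$ be the least dimension of a nontrivial real representation of $\mathfrak g$. Let $c(\GG)$ be the least positive dimension of a homogeneous space of a compact simple Lie group whose complexified Lie algebra is a simple factor of $\mathfrak g\otimes\mathbb C$.

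\begin{cor}\label{c:zimmer}
Let $\Gamma$ be a lattice in a connected linear semisimple Lie group $\GG$, all of whose simple factors have real rank at least two. Suppose that
\[d<\min\{n(\GG),c(\GG)\}.\]
Then every $C^1$ action of $\Gamma$ on $M$ that preserves a Borel probability measure has finite image.
\end{cor}

When the measure is a volume, this is the finiteness assertion of Zimmer's conjecture for volume preserving actions, with the dimension bound formulated in \cite{BFH}. We do not treat the remaining parts of that conjecture, which concern actions without an invariant measure and the existence of smooth invariant metrics.

Corollary~\ref{c:aut} gives an infinite kernel rather than a finite image, and its constant is unlikely to be optimal. In view of the action on $S^{n-1}$ through $\GL_n(\Z)$, the best one could hope for is a positive answer to the following.

\begin{que}
For large $n$ and $d<n-1$, does every $C^1$ action on $M$ of a finite index subgroup of $\Aut(F_n)$ have finite image?
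\end{que}

\subsection{Notes and references}

The outline of the proof resembles that of \cite{KK}. There, commutation first forces certain elements to act trivially on each other's supports. The Two--jumps Lemma of Baik, Kim and Koberda \cite{BKK} then compares consecutive jumps at shrinking scales, and continuity of the derivative leaves only finitely many configurations. This finiteness produces an element of the kernel.

Those lemmas use the order on the line, so they do not apply here literally. Proposition~\ref{p:tame} parallels the first step: commutation forces all but $d$ factors to preserve a measure on frames. Lemma~\ref{l:jumps} parallels the second: two consecutive small jumps are almost equal, so they cannot occur at arbitrarily small scales inside compact subgroups. Thurston stability \cite{Thurston} then produces the kernel.

On the circle, the closest earlier result to Theorem~\ref{t:main} is due to Parwani \cite{Parwani}, who treated $C^1$ actions of a product of two finitely generated perfect groups. Navas \cite{Navas} treated a single Kazhdan group in regularity above $C^{3/2}$. See \cite{DEKK} for recent commutation obstructions to piecewise linear actions.

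In higher dimensions, Bridson and Vogtmann \cite{BV} and Ye \cite{Ye} restricted actions of $\Aut(F_n)$ under hypotheses on the homology or the Euler characteristic of $M$. Their arguments use torsion and do not pass to finite index subgroups. Theorems on lattices do not apply either, since higher rank lattices have finite image in $\Out(F_n)$ \cite{BW}. To our knowledge, no lower bound growing with $n$ was known in Corollary~\ref{c:aut}.

Brown, Fisher and Hurtado \cite{BFH,BFH2} proved the volume preserving conjecture for $C^2$ actions when $d$ is at most the minimal resonant codimension of $\GG$. This is the full range for $\SL_n(\R)$ and several other groups. An, Brown and Zhang \cite{ABZ} improved the range for non-split groups, and Brown, Damjanovi\'c and Zhang \cite{BDZ} obtained $C^1$ results. As far as we know, Corollary~\ref{c:zimmer} is new in general even for $C^\infty$ actions. For split $E_8$, the resonant codimension gives $d\le57$, while the corollary gives $d\le111$.

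Three ideas are borrowed. Zimmer \cite{Zimmer} proved that a volume preserving action of a Kazhdan group with an invariant measurable metric has discrete spectrum; see also \cite{FS}. Lemma~\ref{l:compact} adapts his argument to frames and to singular measures. The resulting compact group could a priori be profinite, and the new point is that Lemma~\ref{l:jumps} excludes this. Ruling out small subgroups by doubling a displacement is classical in Hilbert's fifth problem \cite{MZ}. Finally, passing to a direction in which all Lyapunov exponents vanish is an idea of Brown, Rodriguez Hertz and Wang \cite{BRHW}.

\section{Background on Kazhdan groups and frames}

\subsection{Property (T)}

The following facts can be found in \cite{BHV}. Kazhdan groups are finitely generated and have finite abelianization. They are closed under quotients, finite direct products and finite index subgroups.

Let $S$ be a finite symmetric generating set of a Kazhdan group $G$, with $1\in S$. There is a constant $\kappa$ such that for every unitary representation $(\pi,\mathcal H)$ and every $f\in\mathcal H$,
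\begin{equation}\label{e:T}
\operatorname{dist}(f,\mathcal H^G)\le\kappa\max_{s\in S}\|\pi(s)f-f\|.
\end{equation}
If $\mathcal H^G=0$, then the operator $|S|^{-1}\sum_{s\in S}\pi(s)$ has norm less than one.

\begin{lem}\label{l:rank}
A compact Lie group of rank $r$ contains at most $r$ pairwise commuting infinite Kazhdan subgroups.
\end{lem}
\begin{proof}
Consider the identity component of the closure of such a subgroup. It is nontrivial and has a dense subgroup with finite abelianization, so it is semisimple. The sum of pairwise commuting semisimple Lie subalgebras is direct, so their ranks add.
\end{proof}

\subsection{The frame bundle}

Fix a smooth embedding $M\subset\R^D$, and give $M$ the induced metric. A \emph{frame} at $x$ is a linear isomorphism $\xi\colon\R^d\to T_xM$. A $C^1$ diffeomorphism $g$ acts on frames by $g\xi=D_xg\circ\xi$. Put
\[|\xi|=\max\{\|\xi\|,\|\xi^{-1}\|\},\qquad \|g\|_x=\max\{\|D_xg\|,\|(D_xg)^{-1}\|\}.\]

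In a chart, a frame is a pair $(x,A)$ with $A\in\GL_d(\R)$. The measure
\[dm=|\det A|^{-1}\,dx\cdot|\det A|^{-d}\,dA\]
is preserved by $C^1$ changes of coordinates, because its second factor is Haar measure. It therefore defines an infinite measure $m$ on $\Fr M$ that is invariant under $\Diff^1(M)$. We write $\pi$ for the resulting unitary representation on $L^2(\Fr M,m)$. Computing with an orthonormal basis of each tangent space gives a constant $C$ such that, for $R\ge1$ and $0<r\le1$,
\begin{equation}\label{e:vol}
m\{|\xi|\le R\}\le CR^{3d^2},\qquad
m\{|\xi|\le2,\ \xi\text{ based in }B(x,r)\}\ge r^d/C.
\end{equation}

\begin{lem}\label{l:deriv}
Let a countable group $G$ of $C^1$ diffeomorphisms preserve a probability measure on $\Fr M$, with projection $\nu$. At $\nu$--almost every fixed point $x$ of $G$, the group $\{D_xg\mid g\in G\}$ is relatively compact.
\end{lem}
\begin{proof}
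At almost every fixed point, the conditional measure on the fiber is $G$--invariant. Identify the fiber with $\GL_d(\R)$, and choose a compact set $Q$ of measure greater than $1/2$. Every derivative $A$ satisfies $AQ\cap Q\ne\varnothing$, so $A\in QQ^{-1}$.
\end{proof}

Thurston's stability theorem \cite{Thurston} concerns finitely generated groups of germs of $C^1$ diffeomorphisms of $(\R^d,0)$ whose derivatives at $0$ are the identity. It says that such a group, if nontrivial, has a nontrivial homomorphism to $\R$.

\begin{lem}\label{l:thurston}
If a $C^1$ action of a Kazhdan group on $M$ has a finite orbit in $\Fr M$, then it has finite image.
\end{lem}
\begin{proof}
The stabilizer $G_0$ of a frame in this orbit is a finite index Kazhdan subgroup. The set of points that $G_0$ fixes with identity derivative is nonempty and closed. It is open by Thurston's theorem and finite generation. Hence it is all of $M$.
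\end{proof}

\subsection{Lyapunov exponents}

We use the multiplicative ergodic theorem for commuting transformations in the following form; see \cite{BRHW2}.

\begin{thm}\label{t:os}
Let $\Z^\ell$ act on a standard probability space, preserving the measure. Let $A(a,z)\in\GL_d(\R)$ be a measurable cocycle such that $A(a,\cdot)^{\pm1}$ is bounded for each $a\in\Z^\ell$. Then almost every $z$ determines linear forms $\chi_1,\dots,\chi_d$ on $\R^\ell$, which are measurable in $z$ and invariant under the action, such that
\[\lim_{j\to\infty}\frac1j\log\max_{\pm}\|A(ja,z)^{\pm1}\|=\max_i|\chi_i(a)|\qquad\text{for all }a\in\Z^\ell.\]
\end{thm}

\section{Invariant measures on the frame bundle}

This section proves Theorem~\ref{t:frames}. We keep its hypotheses throughout, and we fix a generating set $S$ as in \eqref{e:T}.

\subsection{Finding a compact group}

\begin{lem}\label{l:compact}
There are a compact metrizable group $K$, a homomorphism $G\to K$ with dense image, and a measurable map $p\colon K\to\Fr M$ carrying Haar measure to $\tilde\nu$, such that
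\[p(gk)=g\,p(k)\]
for every $g\in G$ and almost every $k$.
\end{lem}
\begin{proof}
Let $\mathcal H=L^2(\Fr M,m)$, and let $B\subset\R^d$ be the open unit ball. For a frame $\xi$ at $x$ and $\eps>0$, put
\[a_{\xi,\eps}(v)=\exp_x(\eps\,\xi v),\qquad v\in B.\]
If $\eps\|\xi\|$ is less than the injectivity radius, then
\[\hat a_{\xi,\eps}(v,A)=\eps^{-1}D_va_{\xi,\eps}\circ A\]
embeds $\Fr B=B\times\GL_d(\R)$ in $\Fr M$. It sends $(0,I)$ to $\xi$ and multiplies $m$ by $\eps^d$.

Fix a continuous compactly supported function $\psi$ on $\Fr B$ of $L^2$ norm one. Define a unit vector of $\mathcal H$ by
\[\phi_\eps(\xi)=\eps^{-d/2}\,\psi\circ\hat a_{\xi,\eps}^{-1},\]
extended by zero. For the remaining frames, set $\phi_\eps(\xi)=0$.

Fix $g$ and $\xi$. The map $a_{g\xi,\eps}^{-1}\circ g\circ a_{\xi,\eps}$ has the form $v\mapsto\eps^{-1}b(\eps v)$, where $b$ is a $C^1$ germ with $b(0)=0$ and $D_0b=I$. As $\eps\to0$, it converges to the identity in the $C^1$ topology on compact sets. The map it induces on frames is $\hat a_{g\xi,\eps}^{-1}\circ g\circ\hat a_{\xi,\eps}$, which preserves $m$. It follows that
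\[\|\pi(g)\phi_\eps(\xi)-\phi_\eps(g\xi)\|\longrightarrow0.\]
By bounded convergence, $\phi_\eps$ is almost invariant in the unitary representation $L^2(\tilde\nu;\mathcal H)$. The invariant vectors of this representation are the equivariant maps $\Fr M\to\mathcal H$.

Now choose functions $\psi_i$ whose supports shrink to $(0,I)$. By \eqref{e:T}, we can choose $\eps_i\to0$ so that the corresponding map $\phi_i$ is within $2^{-i}$ of an equivariant map $\Phi_i$. For almost every $\xi$, we have $\|\Phi_i(\xi)-\phi_i(\xi)\|\to0$, and the supports of $\phi_i(\xi)$ shrink to $\xi$. Hence
\[\Phi=(2^{-i}\Phi_i)_{i\ge1}\colon\Fr M\longrightarrow\bigoplus_{i\ge1}\mathcal H\]
is equivariant, and injective on a conull Borel set.

Let $Z$ be the support of $\Phi_*\tilde\nu$. The group $G$ acts on $Z$ by isometries. By ergodicity, for each $r>0$ the balls of radius $r$ about almost all points have the same positive measure. Thus $Z$ is totally bounded, and hence compact.

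Let $K$ be the closure of the image of $G$ in the isometry group of $Z$. The measure $\Phi_*\tilde\nu$ is $K$--invariant and ergodic. It is therefore the image of Haar measure under an orbit map $k\mapsto kz_0$. We take $p(k)=\Phi^{-1}(kz_0)$.
\end{proof}

\subsection{Two jumps}

Fix $K$ and $p$ as above, and let $x(k)\in M$ be the base point of $p(k)$. Right translations of $K$ preserve Haar measure and commute with $G$. They also act continuously on measurable functions, for convergence in measure. Hence
\[L=\{h\in K\mid x(kh)=x(k)\text{ for almost every }k\}\]
is a closed subgroup. The set of $k$ with $x(kh)=x(k)$ is $G$--invariant, and $G$ acts ergodically on $K$. So if $h\notin L$, then $x(kh)\ne x(k)$ almost everywhere.

Let $\Pi_y$ be the orthogonal projection of $\R^D$ onto $T_yM$. We define
\[\theta(k)=p(k)^{-1}\circ\Pi_{x(k)},\qquad
\Delta_h(k)=x(kh)-x(k),\qquad
\delta_h(k)=\theta(k)\Delta_h(k).\]
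Thus $\delta_h(k)\in\R^d$ is the jump from $x(k)$ to $x(kh)$, read in the frame $p(k)$. Let $r(h)$ be the least median of $|\delta_h|$. The function $r$ vanishes on $L$. It is bounded on $K$, because $|\delta_h|\le\|\theta\|\operatorname{diam}M$.

In the next lemma, $h$ tends to $1$ through $K\setminus L$. The symbol $o(1)$ denotes a function on $K$, depending on $h$, that tends to zero in measure. The idea is that differentiability makes $\delta_h$ almost invariant under $G$, and property (T) then makes it almost constant.

\begin{lem}[Two jumps]\label{l:jumps}
If $h\notin L$ is close to $1$, then $r(h)>0$. Moreover, there are unit vectors $u_h\in\R^d$ such that
\[\frac{\delta_h}{r(h)}=u_h+o(1),\qquad
\frac{\delta_{h^2}}{r(h)}=2u_h+o(1),\qquad
\frac{\delta_{h^{-1}}}{r(h)}=-u_h+o(1).\]
\end{lem}
\begin{proof}
We have $\Delta_h=o(1)$. Nearby points $y,y'\in M$ satisfy $|y'-y|\le2|\Pi_y(y'-y)|$. Hence, outside a set whose measure tends to zero,
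\begin{equation}\label{e:chord}
0<|\Delta_h(k)|\le2\|p(k)\|\,|\delta_h(k)|.
\end{equation}
In particular, $r(h)>0$ for $h$ close to $1$.

Let $s\in S$. Since $s$ is $C^1$ and $M$ is compact,
\[\frac{|s(y')-s(y)-D_ys\,\Pi_y(y'-y)|}{|y'-y|}\longrightarrow0\]
uniformly as $|y'-y|\to0$. Take $y=x(k)$ and $y'=x(kh)$, so that $s(y')-s(y)=\Delta_h(sk)$. Equivariance of $p$ gives
\[\theta(sk)\circ D_{x(k)}s\circ\Pi_{x(k)}=\theta(k).\]
The functions $\|\theta(sk)\|$ and $\|p(k)\|$ are finite and do not depend on $h$. Applying $\theta(sk)$ and using \eqref{e:chord}, we obtain
\begin{equation}\label{e:inv}
|\delta_h(sk)-\delta_h(k)|\le o(1)\,|\delta_h(k)|
\end{equation}
outside a set whose measure tends to zero.

Let $\tau$ be the radial retraction of $\R^d$ onto the closed ball of radius $2$, and put
\[f_h=\tau\bigl(\delta_h/r(h)\bigr).\]
If $|b|\le\eta|a|$ with $\eta\le1/2$, then $|\tau(a+b)-\tau(a)|\le4\eta$. So \eqref{e:inv} gives $f_h(sk)-f_h(k)=o(1)$. Since $f_h$ is bounded, this convergence holds in $L^2(K)$. The $G$--invariant functions on $K$ are constant, so \eqref{e:T} yields
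\[f_h=\int_Kf_h+o(1).\]
The number $1$ is a median of $|f_h|$, and therefore the norm of $\int_Kf_h$ tends to $1$. Let $u_h$ be the direction of this integral. Since $f_h=\delta_h/r(h)$ wherever $|f_h|<2$, the first formula follows.

By this formula and \eqref{e:chord}, the functions $\Delta_h/r(h)$ are bounded in measure, and so are their right translates. We also have $\theta(k)-\theta(kh^{\pm1})=o(1)$. The other two formulas now follow from the identities
\begin{align*}
\delta_{h^2}(k)&=\delta_h(k)+\delta_h(kh)+\bigl(\theta(k)-\theta(kh)\bigr)\Delta_h(kh),\\
\delta_{h^{-1}}(k)&=-\delta_h(kh^{-1})-\bigl(\theta(k)-\theta(kh^{-1})\bigr)\Delta_h(kh^{-1}).\qedhere
\end{align*}
\end{proof}

\subsection{Finding a Lie group}

For $h\notin L$, define
\[v(h)=\int_K\frac{\delta_h(k)}{|\delta_h(k)|+|\Delta_h(k)|}\,dk\in\R^d.\]
The denominator is almost everywhere positive, and the integrand has norm at most one. By bounded convergence in measure, $v$ is continuous on $K\setminus L$. It depends only on the coset $hL$.

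\begin{lem}\label{l:nss}
There is a symmetric open neighborhood $U$ of $1$ in $K$ such that:
\begin{enumerate}
\item every subgroup of $K$ contained in $U$ lies in $L$;
\item $v(h)\ne v(h^{-1})$ for all $h\in U\setminus L$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{l:jumps}, we can choose $U$ so that
\[r(h^2)\ge\tfrac32\,r(h)>0\qquad\text{for all }h\in U\setminus L.\]
In particular, $h^2\notin L$ for such $h$. Suppose that a subgroup contained in $U$ has an element $h\notin L$. By induction, $r(h^{2^j})\ge(3/2)^jr(h)$ for all $j$. This contradicts the boundedness of $r$, and proves (1).

For (2), put $c=\int_K(1+2\|p(k)\|)^{-1}dk>0$. Apply Lemma~\ref{l:jumps}, together with \eqref{e:chord} for $h$ and for $h^{-1}$. As $h\to1$ through $K\setminus L$, we get
\[\liminf\,\langle v(h),u_h\rangle\ge c,\qquad
\limsup\,\langle v(h^{-1}),u_h\rangle\le-c.\]
So (2) holds after shrinking $U$.
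\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:frames}]
By the Peter--Weyl theorem, $U$ contains a closed normal subgroup $N$ such that $\bar K=K/N$ is a Lie group. Lemma~\ref{l:nss}(1) gives $N\le L$. Put $\bar L=L/N$, so that $K/L=\bar K/\bar L$.

By Fubini's theorem, $x$ agrees almost everywhere with a right $L$--invariant map. This gives the required equivariant map $\bar K/\bar L\to M$.

It remains to bound the dimension. Let $\mathfrak m$ be a complement to the Lie algebra of $\bar L$ in that of $\bar K$. We may assume that $\mathfrak m\neq0$. Let $\Sigma\subset\mathfrak m$ be a small sphere centered at $0$. For $Y\in\Sigma$, the element $\exp Y$ lies outside $\bar L$. It has a lift $h\in U$, because the quotient map is open, and then $h^{-1}$ lifts $\exp(-Y)$.

By Lemma~\ref{l:nss}(2), the continuous map
\[\Sigma\longrightarrow\R^d,\qquad Y\longmapsto v(\exp Y)\]
takes different values at every pair of antipodal points. The Borsuk--Ulam theorem implies that $\dim\Sigma<d$. Hence $\dim\bar K/\bar L=\dim\mathfrak m\le d$.
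\end{proof}

\section{Proof of Theorem~\ref{t:main}}

For $J\subset\{1,\dots,\ell\}$, write $H_J=\prod_{j\in J}H_j$.

\subsection{Taming the factors}

There are only $d$ Lyapunov exponents. So a suitable choice of $d$ factors can undo the distortion created by a random word in the other factors. Because the factors commute, this correction does not affect the spectral estimate for the random word.

\begin{prop}\label{p:tame}
Let $H_1,\dots,H_\ell$ be Kazhdan groups with $\ell>d$, and let their product act on $M$ by $C^1$ diffeomorphisms. Then for some $J$ with $|J|=\ell-d$, the group $H_J$ preserves a probability measure on $\Fr M$.
\end{prop}
\begin{proof}
Choose finite symmetric generating sets $S_j\subset H_j$ containing $1$. Let $P_J$ be the average of $\pi$ over $\prod_{j\in J}S_j$.

If $f\in L^2(\Fr M,m)$ is an $H_J$--invariant unit vector, then $|f|^2m$ is an invariant probability measure. So if the proposition fails, there is $\gamma>0$ such that
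\begin{equation}\label{e:gap}
\|P_J\|\le e^{-\gamma}\qquad\text{whenever }|J|=\ell-d.
\end{equation}
Fix $0<\eps<\gamma/(6d^2)$.

\emph{Step 1: an invariant measure for the shifts.}
Let $\Omega=\prod_jS_j^{\Z}$, and let $\sigma_j$ shift the $j$th sequence. The homeomorphisms
\[T_j(\omega,x)=(\sigma_j\omega,\ \omega_j(0)x)\]
of $\Omega\times M$ commute. For $a\in\Z^\ell$, write $T^a(\omega,x)=(\sigma^a\omega,g_a(\omega)x)$. The $H_j$--component of $g_a(\omega)$ depends only on $a_j$ and $\omega_j$. When $a_j\ge0$, it is $\omega_j(a_j-1)\cdots\omega_j(0)$.

Consider the probability measures on $\Omega\times M$ with the following property. The coordinates $\omega_j(i)$ with $i\ge0$ are independent and uniformly distributed, and they are jointly independent of the pair formed by $x$ and the coordinates with $i<0$. These measures form a nonempty compact convex set, which each $T_j$ maps into itself. By the Markov--Kakutani theorem, one such measure $\mathbb P$ is invariant under every $T_j$.

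\emph{Step 2: a direction of small distortion.}
Apply Theorem~\ref{t:os} to the cocycle $D_xg_a(\omega)$, using a measurable orthonormal trivialization of $TM$. At almost every point, the common kernel of $\chi_1,\dots,\chi_d$ has codimension at most $d$. It therefore contains a vector $t$ with $t_j=1$ for all $j$ in some set $J$ of size $\ell-d$.

Rounding $qt$ for a large integer $q$ gives $a\in\Z^\ell$ with
\[a_j=q\quad(j\in J),\qquad\max_i|\chi_i(a)|<\eps q.\]
There are countably many choices of $(J,q,a)$. Fix one for which the last inequality holds on an invariant set $\mathcal E$ of measure $2\beta>0$.

Replace $(q,a)$ by a large multiple. By bounded convergence, we may then assume that $\eps q\ge1$ and that
\[\varphi(\omega,x)=\log\|g_a(\omega)\|_x\ge0\]
has average at most $\eps q$ over $\mathcal E$. Let $n\ge1$. By invariance and Markov's inequality, the event
\begin{equation}\label{e:sum}
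\sum_{i=0}^{n-1}\varphi\bigl(T^{ia}(\omega,x)\bigr)\le2\eps qn
\end{equation}
has probability at least $\beta$.

The element $g_a(\omega)$ ranges over a finite set. Choose $0<r_0\le1$ so that, for each $g$ in this set, $\log\|g\|_y$ varies by at most $1$ on every ball of radius $r_0$. Put $N=qn$ and $\lambda=3\eps N$. We claim that \eqref{e:sum} implies
\begin{equation}\label{e:ball}
\|g_{na}(\omega)\|_y\le e^\lambda\qquad\text{for all }y\in B(x,r_0e^{-\lambda}).
\end{equation}
Suppose inductively that $\|g_{ia}(\omega)\|_y\le e^\lambda$ on this ball, where $i<n$. Then $g_{ia}(\omega)$ maps the ball into the $r_0$--ball about $g_{ia}(\omega)x$. There the next factor contributes at most $\varphi(T^{ia}(\omega,x))+1$ to the logarithm of the distortion. All these contributions add up to at most $2\eps qn+n\le\lambda$, which proves the claim.

\emph{Step 3: the contradiction.}
Write $g_{na}(\omega)=ww'$, with $w\in H_J$ and $w'\in\prod_{j\notin J}H_j$. The element $w$ is the position after $N$ steps of the random walk defining $P_J$, and it is independent of $(x,w')$. By Fubini's theorem, we can fix $x$ and $w'$ so that \eqref{e:ball} holds with probability at least $\beta$ over $w$.

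Let $E$ be the set of frames with $|\xi|\le2$ that are based in $B(x,r_0e^{-\lambda})$, and let $E'=\{|\xi|\le2e^\lambda\}$. When \eqref{e:ball} holds, we have $ww'E\subset E'$. Since $w'$ preserves $m$, inequality \eqref{e:gap} gives
\[\beta\,m(E)\le\bigl\langle P_J^N1_{w'E},\,1_{E'}\bigr\rangle
\le e^{-\gamma N}m(E)^{1/2}m(E')^{1/2}.\]
By \eqref{e:vol}, there is a constant $C'$, independent of $n$, with
\[e^{2\gamma N}\le C'e^{4d^2\lambda}=C'e^{12d^2\eps N}.\]
Letting $n\to\infty$ contradicts the choice of $\eps$.
\end{proof}

\subsection{Counting the factors}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $J$ from Proposition~\ref{p:tame}. Passing to an ergodic component, we get an $H_J$--ergodic probability measure $\tilde\nu$ on $\Fr M$. Apply Theorem~\ref{t:frames} to $H_J$, and let $Y$ be a connected component of $K/L$.

The identity component $K^0$ acts on $Y$ through a compact Lie group. This group has rank at most $d$. Indeed, a torus acting faithfully on a connected manifold has an orbit with trivial stabilizer, by the principal orbit theorem.

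For each $j\in J$, the preimage of $K^0$ in $H_j$ has finite index. By Lemma~\ref{l:rank}, at most $d$ of these preimages act on $Y$ with infinite image. So there is a set $J'\subset J$ with $|J'|\ge\ell-2d$ such that, for each $j\in J'$, some finite index subgroup $H_j'\le H_j$ acts trivially on $Y$.

The component $Y$ has positive measure. Hence the fixed set of $\prod_{j\in J'}H_j'$ in $M$ has positive $\nu$--measure. By Lemma~\ref{l:deriv}, this set contains a point $x$ at which all the derivatives lie in a conjugate of $\mathrm O(d)$.

The rank of $\mathrm O(d)$ is at most $d/2$, while $|J'|\ge\ell-2d>d/2$. By Lemma~\ref{l:rank}, some $H_j'$ has only finitely many derivatives at $x$. Then $H_j$ has a finite orbit in $\Fr M$, and Lemma~\ref{l:thurston} shows that its image is finite.
\end{proof}

\section{Automorphism groups of free groups}

Kaluba, Nowak and Ozawa \cite{KNO} proved that $\Aut(F_5)$ is a Kazhdan group.

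\begin{proof}[Proof of Corollary~\ref{c:aut}]
Extending automorphisms so that they fix the last generator embeds $\Aut(F_{n-1})$ in both $\Aut(F_n)$ and $\Out(F_n)$. Since $n-1\ge15d$, disjoint sets of five generators give a subgroup
\[\Aut(F_5)^{3d}\le\Aut(F_{n-1}).\]
A finite index subgroup of the ambient group meets each of these $3d$ factors in an infinite Kazhdan group. By Theorem~\ref{t:main}, one of these intersections acts with finite image. So the kernel is infinite, and the lower bound $n/15$ follows.

For the upper bound, let $\Aut(F_n)$ act by precomposition on
\[\operatorname{Hom}(F_n,\SU(2))=\SU(2)^n.\]
This is an analytic action on a closed connected manifold of dimension $3n$. It is faithful, because injective homomorphisms $F_n\to\SU(2)$ exist and have trivial stabilizer.
\end{proof}

\section{Lattices in Lie groups}

Let $\GG$ and $\Gamma$ be as in Corollary~\ref{c:zimmer}. After passing to a finite cover and taking the preimage of $\Gamma$, we may assume that $\GG$ is the group of real points of a simply connected algebraic group. The lattice $\Gamma$ is a Kazhdan group \cite{BHV}. We need two superrigidity theorems, both of which also apply to finite index subgroups of $\Gamma$.

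The first is Zimmer's cocycle superrigidity theorem, in the form given by Fisher and Margulis \cite[Theorem 1.4]{FM}. Consider a cocycle with values in $\GL_d(\R)$ over an ergodic probability measure preserving action of $\Gamma$, and suppose that it is bounded for each element of $\Gamma$. Then it is measurably cohomologous to $\rho(\gamma)c(\gamma,x)$, where $\rho\colon\GG\to\GL_d(\R)$ is a continuous representation and $c$ takes values in a compact subgroup.

The second is due to Margulis \cite[Chapter IX, \S6]{Margulis}. If $\Gamma$ has dense image in a compact Lie group $K$, then $K^0$ is semisimple, and every simple factor of its complexified Lie algebra is isomorphic to a simple factor of $\mathfrak g\otimes\mathbb C$. In particular, a smooth action of $K^0$ on a manifold of dimension less than $c(\GG)$ is trivial.

\begin{proof}[Proof of Corollary~\ref{c:zimmer}]
We may assume that the invariant measure is ergodic. Apply cocycle superrigidity to the derivative cocycle. Since $d<n(\GG)$, the representation $\rho$ is trivial. So there is a measurable choice of frames in which the derivative cocycle takes values in a compact group. Averaging over that group gives an invariant probability measure on $\Fr M$. Let $\tilde\nu$ be an ergodic component, with projection $\nu$.

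Apply Theorem~\ref{t:frames}. Since $\dim K/L\le d<c(\GG)$, the group $K^0$ acts trivially on $K/L$. Hence a finite index subgroup $\Gamma_0\le\Gamma$ fixes $\nu$--almost every point.

By Lemma~\ref{l:deriv}, at one of these points the derivatives of $\Gamma_0$ have compact closure $C$. The group $C^0$ acts faithfully on the tangent space, which has dimension $d<c(\GG)$. By Margulis's theorem, $C^0$ is trivial. Thus $\Gamma$ has a finite orbit in $\Fr M$, and Lemma~\ref{l:thurston} completes the proof.
\end{proof}

\end{document}
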